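# Parallel Transport between Brauer Pairs and the Gluing of Külshammer–Puig Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Külshammer–Puig classes of any block of a finite group are the restrictions of one second cohomology class of its centric fusion category, as conjectured by Linckelmann. More generally, we glue the Clifford extensions attached to the centric Brauer pairs of any normal subgroup, compatibly with group and field automorphisms. The class is obtained as a flat gerbe whose parallel transport is defined by coends over categories of fundamental complexes. For odd primes this requires an integer-valued dimension function on blocks of defect zero, which we construct. Finally, we show that for odd primes no transitive parallel transport can depend on the local endopermutation modules alone.

## 1 Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and $G$ a finite group. A block of $kG$ determines a fusion system $\mathcal F$ and, for every $\mathcal F$-centric subgroup $Q$, a *Külshammer–Puig class*
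$$\alpha_Q\in H^2(\operatorname{Aut}_{\mathcal F}(Q);k^\times),$$
see [KP90]. These are the local data in which the weight conjectures are expressed [KLLS18].

The classes $\alpha_Q$ are defined one subgroup at a time. Linckelmann conjectured that they are the restrictions of a single class on the category $\mathcal F^c$ of centric subgroups [Lin04, Conjecture 4.2]. This is the *gluing problem*. A solution is assumed in his reformulations of Alperin's weight conjecture by twisted category algebras and by Bredon cohomology [Lin04, Lin05]. The classes are known to agree on the stabilizers of chains [Lin18, Theorem 8.14.5]. The difficulty is to identify the corresponding central extensions coherently.

We solve the problem in a more general setting. Let $G$ be normal in a finite group $\Gamma$. A centric Brauer pair $x=(Q,e)$ of $G$ has a unique simple $kC_G(Q)e$-module $V$, on which the stabilizer $\Gamma_x$ acts projectively. This gives the *Clifford extension*
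$$\frac{\{(g,\varphi)\in\Gamma_x\times \mathrm{GL}(V)\ :\ \varphi h\varphi^{-1}=ghg^{-1}\text{ on }V\text{ for all }h\in C_G(Q)\}}{\{(c,\ v\mapsto cv)\ :\ c\in C_G(Q)\}}\tag{1.1}$$
of $\Gamma_x/C_G(Q)$ by $k^\times$. For $\Gamma=G$ the inverse of its class is $\alpha_Q$. Let $\mathcal D_\Gamma$ be the category of centric Brauer pairs of $G$ whose morphisms $x\to y$ are the cosets $gC_G(Q)$ with $g\in\Gamma$ and $gx\le y$.

**Main Theorem.** *The category $\mathcal D_\Gamma$ has a central extension by $k^\times$ whose automorphism groups are the Clifford extensions. It is natural for isomorphisms of $(\Gamma,G)$ and for automorphisms of $k$. In particular, for every block of every finite group there is a class $\alpha\in H^2(\mathcal F^c;k^\times)$ which restricts to $\alpha_Q$ for every centric $Q$.*

The method comes from the construction of an extended field theory from a flat gerbe by Müller and Woike [MW18]. They keep the groupoid of all fundamental cycles of a manifold, define transport between 2-lines as a coend over such groupoids, and obtain coherence from gluing cycles. For us, the 2-line at $x$ consists of the simple modules of $e$, and an interval $[x,y]$ of Brauer pairs takes the place of a bordism. Fundamental cycles are replaced by complexes of permutation modules whose fixed point complexes have homology in a single degree.

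A manifold comes with a dimension, whereas a Brauer pair does not. For $p=2$ this causes no trouble. For odd $p$ the degrees must be prescribed consistently, and Section 3 constructs a dimension function for this purpose. The classification of finite simple groups enters only there, through the structure of outer automorphism groups. Section 4 constructs the transport and proves the Main Theorem. Section 5 shows that some datum beyond the endopermutation modules is unavoidable.

The gluing problem was solved for tame blocks by Park [Par10], for the fusion systems of symmetric groups by Libman [Lib], and for several families of defect 2-groups in [CG10, Sam10]. In the preprint [Pui15], Puig announced the case $\Gamma=G$, for the larger class of nilcentralized pairs, as a consequence of the "folder structure" of [Pui09, Theorem 11.32]. The problem continued to be posed afterwards, see [LS17]. As we recall it, this folder structure is assembled from splittings attached to Dade algebras, the polarizations of [Pui09, Chapter 9]. Proposition 5.2 shows that natural splittings of this kind cannot be transitive for odd $p$. We have not compared our axioms with Puig's line by line, and we use neither [Pui09] nor [Pui15]. The version for normal subgroups, the Galois naturality and the dimension function go beyond the announced statement. We do not treat the variant of the problem for abstract saturated fusion systems.

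## 2 Blocks of defect zero and centric Brauer pairs

All modules are finite-dimensional. For standard block theory we refer to [Thé95, Lin18].

### 2.1 A reminder on endopermutation modules

Let $P$ be a finite $p$-group and $T\le P$. The *Brauer quotient* $M(T)$ of a module $M$ is $M^T$ modulo traces from proper subgroups of $T$. The quotient map is $\operatorname{Br}_T$. For a permutation module, the $T$-fixed basis elements form a basis of $M(T)$. On permutation modules the construction is transitive and commutes with tensor products and duals. Summands of permutation $P$-modules are permutation modules.

An action of $P$ on a matrix algebra $S=\operatorname{End}_k(V)$ lifts uniquely to $V$. The module $V$ is an *endopermutation module* if $S$ is a permutation module, and it is *capped* if moreover $S(P)\ne0$. In that case $S(T)$ is again a matrix algebra $\operatorname{End}_k(V[T])$.

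Two capped endopermutation modules $V,V'$ have the same class in the *Dade group* $D(P)$ if and only if $\operatorname{Hom}_k(V,V')$ is a permutation module. Addition is the tensor product, and a capped summand of $V$ has the same class as $V$. Restriction and *deflation* $V\mapsto V[T]$ induce homomorphisms of Dade groups.

Let $E$ be an elementary abelian $p$-group. For $T<E$ let $\Omega_{E/T}$ be the class of the augmentation ideal of $k[E/T]$, and put $\Omega_E=\Omega_{E/1}$.

**Theorem 2.1** (Dade [Dad78]). *The group $D(E)$ is the direct sum of the cyclic groups generated by the $\Omega_{E/T}$, $T<E$. The order of $\Omega_{E/T}$ is infinite if $|E/T|>p$, is $2$ if $|E/T|=p$ is odd, and is $1$ if $|E/T|=2$.*

Let $\omega_T$ be the indicator function of the set of subgroups of $T$. Every integer-valued function $n$ on the subgroups of $E$ is uniquely of the form $\sum_{T\le E}a_T\omega_T$ with $a_T\in\mathbb Z$. Bouc's homomorphism [Bou04] is
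$$\Psi(n)=\sum_{T<E}a_T\,\Omega_{E/T}.$$
The restriction of $\Omega_{E/T}$ to $E'\le E$ is $\Omega_{E'/E'\cap T}$, read as $0$ if $E'\le T$. Its deflation to $E/T'$ is $\Omega_{E/T}$ if $T'\le T$ and $0$ otherwise. Hence $\Psi$ commutes with restriction and deflation. It is surjective and kills constant functions. Moreover, a class whose deflations to all proper quotients vanish is a multiple of $\Omega_E$.

### 2.2 Twisted blocks

**Definition 2.2.** A *twisted block* (always of defect zero) is a pair $\mathbf a=(A,b)$. Here $A=\bigoplus_{g\in K}A_g$ is a twisted group algebra over $k$ of a finite group $K$, and $b\neq0$ is a central idempotent such that $Ab$ is a matrix algebra $\operatorname{End}_k(V)$. We call $K$ the group of $\mathbf a$ and put
$$\kappa(\mathbf a)=|K|/\dim V .$$
An *isomorphism* of twisted blocks is a ring isomorphism which matches the homogeneous lines and the idempotents. It is allowed to be semilinear.

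The algebra $A$ is a direct factor of the group algebra of a central $p'$-extension of $K$, and $V$ lifts to a character of defect zero. Thus $\kappa(\mathbf a)$ is prime to $p$, and the decomposition of the regular character gives
$$\operatorname{tr}_V(a)=\kappa(\mathbf a)\,\tau(a)\qquad(a\in Ab),\tag{2.3}$$
where $\tau$ is the coefficient of $1$.

Let $N\trianglelefteq K$ and $A_N=\bigoplus_{g\in N}A_g$. Choose a block idempotent $c$ of $A_N$ with $bc\ne0$. The restriction of $V$ to $A_N$ is semisimple and projective, so $\mathbf a_N=(A_N,c)$ is a twisted block. We have
$$cAc=A_Nc\otimes B,$$
where $B$ is the centralizer of $A_Nc$ in $cAc$. By the Skolem–Noether theorem, $B$ is a twisted group algebra of $\operatorname{St}_K(c)/N$ with homogeneous lines $B\cap A_{gN}$, where $\operatorname{St}$ denotes the stabilizer. Since $cAcb=\operatorname{End}_k(cV)$, the pair $\mathbf a/N=(B,bc)$ is a twisted block. All choices of $c$ are conjugate and give isomorphic results.

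**Lemma 2.4.** *We have $\kappa(\mathbf a)=\kappa(\mathbf a_N)\kappa(\mathbf a/N)$. If $M\le N$ is also normal in $K$, then the group of $\mathbf a/M$ has a normal subgroup $N'$ such that*
$$(\mathbf a_N)_M\cong\mathbf a_M,\qquad(\mathbf a/M)_{N'}\cong\mathbf a_N/M,\qquad(\mathbf a/M)/N'\cong\mathbf a/N.$$

*Proof.* The first claim follows from $\dim V=|K:\operatorname{St}_K(c)|\dim cV$.

For the second, choose a block idempotent $c'$ of $A_M$ with $cc'\ne0$. Then $bcc'\neq0$, which gives the first isomorphism. Put $N'=\operatorname{St}_N(c')/M$. Both $(\mathbf a/M)_{N'}$ and $\mathbf a_N/M$ consist of the centralizer of $A_Mc'$ in $c'A_Nc'$ with the idempotent $cc'$. The algebra of $(\mathbf a/M)/N'$ is therefore the centralizer of $c'A_Ncc'$ in
$$cc'Acc'=c'A_Ncc'\otimes Bc'.$$
This centralizer is $Bc'$, and $a\mapsto ac'$ is the third isomorphism. It matches the homogeneous lines because $\operatorname{St}_K(c)=N(\operatorname{St}_K(c)\cap\operatorname{St}_K(c'))$. ∎

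By an *action* of a $p$-group $P$ on $\mathbf a$ we always mean an action by $k$-linear automorphisms **such that $\operatorname{Br}_P(b)\ne0$**. A $p$-group which stabilizes a line fixes it pointwise. So $A$ is a permutation module, and for $T\le P$ we have $A(T)=\bigoplus_{g\in C_K(T)}A_g$. We obtain twisted blocks
$$\mathbf a(T)=(A(T),\operatorname{Br}_T(b)),$$
on which $N_P(T)/T$ acts. The module $V$ is a capped endopermutation module, and we write $[\mathbf a]\in D(P)$ for its class.

**Lemma 2.5.** *Let $P$ act on $\mathbf a$ and stabilize $N\trianglelefteq K$. For a suitable choice of $c$, the group $P$ acts on $\mathbf a_N$ and $\mathbf a/N$, we have $[\mathbf a]=[\mathbf a_N]+[\mathbf a/N]$, and for all $T\le P$*
$$\mathbf a(T)_{C_N(T)}\cong\mathbf a_N(T),\qquad \mathbf a(T)/C_N(T)\cong(\mathbf a/N)(T).$$

*Proof.* In the sum $b=\sum_c bc$, the non-trivial $P$-orbits contribute traces. So there is a $P$-fixed $c$ with $\operatorname{Br}_P(bc)\ne0$. Put $c_T=\operatorname{Br}_T(c)$. The decomposition $cAc=A_Nc\otimes B$ is equivariant and gives
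$$c_TA(T)c_T=(A_Nc)(T)\otimes B(T).$$
For $T=P$ this shows that $P$ acts on both factors in our sense. The capped summand $cV$ of $V$ is the tensor product of their simple modules, which proves the formula for $[\mathbf a]$.

For general $T$, use $c_T$ in the definition of $\mathbf a(T)_{C_N(T)}$. The displayed equation identifies the algebra of $\mathbf a(T)/C_N(T)$ with $B(T)$. This identification matches the homogeneous lines, since $gN\cap C_K(T)$ is empty or a coset of $C_N(T)$. ∎

**Lemma 2.6.** *Let $p$ be odd and let a group $P$ of order $p$ act on $\mathbf a$. Then $\kappa(\mathbf a)\equiv\pm\kappa(\mathbf a(P))\pmod p$, with the positive sign if and only if $[\mathbf a]=0$.*

*Proof.* Let $i\in(Ab)^P$ project onto an indecomposable capped summand of $V$. This summand has dimension $1$ if $[\mathbf a]=0$ and dimension $p-1$ otherwise. The idempotent $\operatorname{Br}_P(i)$ is primitive, so it has trace $1$ on $V[P]$. Now use (2.3) and $\tau(i)=\tau(\operatorname{Br}_P(i))$. ∎

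### 2.3 Centric Brauer pairs

A *Brauer pair* $x=(Q_x,e_x)$ of $G$ consists of a $p$-subgroup and a block idempotent of $kC_G(Q_x)$. Brauer pairs form a poset, in which the pairs below $y$ correspond bijectively to the subgroups of $Q_y$. If $Q_x\trianglelefteq Q_y$, then $x\le y$ means that $Q_y$ fixes $e_x$ and $\operatorname{Br}_{Q_y}(e_x)e_y=e_y$.

The pair $x$ is *centric* if $Z(Q_x)$ is a defect group of $e_x$. Then every $y\ge x$ is centric and satisfies $C_{Q_y}(Q_x)\le Q_x$. Moreover, the image $\bar e_x$ of $e_x$ is a block of defect zero of $K_x=C_G(Q_x)/Z(Q_x)$. We put
$$\mathbf a_x=(kK_x,\bar e_x),\qquad S_x=kK_x\bar e_x,$$
and denote the poset of centric Brauer pairs of $G$ by $X$.

**Lemma 2.7.** *Let $x\le y$ in $X$ with $Q_x\trianglelefteq Q_y$, and put $T=Q_y/Q_x$. Then $T$ acts on $\mathbf a_x$, and $K_y$ is naturally a normal subgroup of $C_{K_x}(T)$. We have $\mathbf a_x(T)_{K_y}\cong\mathbf a_y$, the group of $\mathbf a_x(T)/K_y$ is trivial, and*
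$$S_y=\bar e_y\,S_x(T)\,\bar e_y .$$

*Proof.* Since $Z(Q_y)=C_G(Q_y)\cap Z(Q_x)$, the group $K_y$ embeds in $K_x$. On the preimage of $C_{K_x}(T)$ in $C_G(Q_x)$, the map $h\mapsto(r\mapsto h^{-1}rhr^{-1})$ is a homomorphism to the $p$-group of functions $Q_y\to Z(Q_x)$. Its kernel is $C_G(Q_y)$. So $K_y$ is normal of $p$-power index in $C_{K_x}(T)$.

Block idempotents are supported on $p$-regular elements, and the $p$-regular elements of $C_G(Q_x)$ map bijectively and equivariantly onto those of $K_x$. Hence $\operatorname{Br}_T(\bar e_x)$ is the image of $\operatorname{Br}_{Q_y}(e_x)$, and $\operatorname{Br}_T(\bar e_x)\bar e_y=\bar e_y\neq0$. Thus $T$ acts, and we may take $c=\bar e_y$.

The group of $\mathbf a_x(T)/K_y$ is a $p$-group. Its twisted group algebra is local, so it has a matrix algebra as a direct factor only if the group is trivial. The formula for $S_y$ follows. ∎

We call an interval $I=[x,z]$ of $X$ *elementary* if $Q_x\trianglelefteq Q_z$ and $E_I=Q_z/Q_x$ is elementary abelian. Its elements $y$ correspond to the subgroups $T_y=Q_y/Q_x$ of $E_I$. Subintervals of elementary intervals are elementary.

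## 3 Construction of the dimension function

In this section $p$ is odd and $m=(p-1)/2$. Fix a generator $\zeta$ of $\mathbb F_p^\times$. For each prime $\ell\ne p$ fix an integer $\lg\ell$ with $\zeta^{\lg\ell}=\ell$ in $\mathbb F_p$. Extend $\lg$ to a homomorphism on the positive rational numbers prime to $p$.

**Theorem 3.1.** *There is an integer-valued isomorphism invariant $\nu$ of twisted blocks with the following properties.*

1. *$\nu(\mathbf a)\equiv\lg\kappa(\mathbf a)\pmod{2m}$.*
2. *$\nu(\mathbf a)=\nu(\mathbf a_N)+\nu(\mathbf a/N)$ for every normal subgroup $N$.*
3. *If an elementary abelian $p$-group $E$ acts on $\mathbf a$, then the function $n_{\mathbf a}(T)=\big(\nu(\mathbf a(T))-\nu(\mathbf a(E))\big)/m$ is integer-valued and $[\mathbf a]=\Psi(n_{\mathbf a})$.*

The reduction to simple groups below follows the pattern of Salminen's work on sources in nilpotent blocks [Sal08]. In the simple case we do not compute $[\mathbf a]$. We use property (3) as the definition of $\nu(\mathbf a)$.

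### 3.1 Actions of rank two

For $|E|=p^2$ let $t(\mathbf a)\in\mathbb Z$ be the coefficient of $\Omega_E$ in $[\mathbf a]$, and put
$$\Delta(\mathbf a)=\nu(\mathbf a)-\sum_{|T|=p}\nu(\mathbf a(T))+p\,\nu(\mathbf a(E)).$$
This is the combination that occurs in the Brauer–Wielandt fixed point formula.

**Lemma 3.2.** *Let $E$ act on $\mathbf a$, and suppose that the integers $\nu(\mathbf a(T))$, $T\le E$, satisfy (1). Then $n_{\mathbf a}$ is integer-valued. Put $\delta=[\mathbf a]-\Psi(n_{\mathbf a})$.*

- *If $|E|\le p$, then $\delta=0$.*
- *If $|E|=p^2$, then $t(\mathbf a)-\Delta(\mathbf a)/m$ is even and $\delta=(t(\mathbf a)-\Delta(\mathbf a)/m)\,\Omega_E$.*
- *In general, $\delta=0$ provided that (3) holds for the action of each section $T'/T$ of order $p^2$ on $\mathbf a(T)$.*

*Proof.* Let $T<T'$ have index $p$. By Lemma 2.6, the difference $\nu(\mathbf a(T))-\nu(\mathbf a(T'))$ is congruent modulo $2m$ to $0$ if the class of $\mathbf a(T)$ in $D(T'/T)$ vanishes, and to $m$ otherwise. This proves integrality and the first item.

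The formation of $\delta$ commutes with restriction and deflation. In the other two items, induction on $|E|$ shows that all proper deflations and restrictions of $\delta$ vanish. So $\delta=t\,\Omega_E$ for some $t\in\mathbb Z$. Restriction to a subgroup of index $p$ shows that $t$ is even if $|E|=p^2$ and zero if $|E|>p^2$. For $|E|=p^2$, the coefficient of $\omega_1$ in $n_{\mathbf a}$ is $\Delta(\mathbf a)/m$, which gives the value of $t$. ∎

We need one consequence of the classification: *if $K$ is a non-abelian finite simple group and $p$ is odd, then the Sylow $p$-subgroups of $\operatorname{Out}(K)$ are metacyclic.* For alternating and sporadic groups and the Tits group they are trivial. For groups of Lie type this follows from [GLS98, Theorem 2.5.12]: a Sylow $p$-subgroup has a cyclic normal subgroup of diagonal automorphisms, or of triality automorphisms in type $D_4$, with cyclic quotient.

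A metacyclic $p$-group of odd order is regular, so it has at most $p^2$ elements of order dividing $p$ [Hup67, III.10]. In particular, it has at most one subgroup isomorphic to $(\mathbb Z/p)^2$.

**Lemma 3.3.** *Let the group $K$ of $\mathbf a=(A,b)$ be non-abelian simple, and let $\Pi$ be the group of $k$-linear automorphisms of $\mathbf a$. Then all subgroups $E\cong(\mathbb Z/p)^2$ of $\Pi$ with $\operatorname{Br}_E(b)\ne0$ are conjugate in $\Pi$.*

*Proof.* Since $\operatorname{Hom}(K,k^\times)=1$, the group $\Pi$ embeds in $\operatorname{Aut}(K)$. It contains $K$, which acts by conjugation with homogeneous units.

If $u\in K$ has order $p$, then $V$ is free over the twisted group algebra of $\langle u\rangle$. So $Ab=\operatorname{End}_k(V)$ is a free $\langle u\rangle$-module, and $\operatorname{Br}_{\langle u\rangle}(b)=0$. Consequently every $p$-subgroup $P\le\Pi$ with $\operatorname{Br}_P(b)\neq0$ meets $K$ trivially.

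Let $E,E'$ be as in the statement. Their images in $\Pi/K\le\operatorname{Out}(K)$ are conjugate, by Sylow's theorem and the facts just recalled. We may therefore assume $KE=KE'$. Since $(Ab)^{KE}=k$, the $KE$-algebra $Ab$ is primitive. Its defect groups are the maximal $p$-subgroups with non-zero Brauer quotient, and they are conjugate [Thé95, §18]. By the preceding paragraph, both $E$ and $E'$ are maximal. ∎

### 3.2 Proof of Theorem 3.1

We use induction on $|K|$. Assume that $\nu$ is defined and satisfies (1)–(3) for all groups of smaller order.

**Definition for simple groups.** If $K$ is trivial or of prime order, put $\nu(\mathbf a)=\lg\kappa(\mathbf a)$. Use the same formula if $K$ is non-abelian simple and $\mathbf a$ has no faithful action of $(\mathbb Z/p)^2$. If there is such an action, by a group $E$, put
$$\nu(\mathbf a)=m\,t(\mathbf a)+\sum_{|T|=p}\nu(\mathbf a(T))-p\,\nu(\mathbf a(E)).\tag{3.4}$$
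A $p$-group that is faithful on $A$ is faithful on $K$, so the right-hand side involves only smaller groups. It is independent of $E$ by Lemma 3.3. It is invariant under semilinear isomorphisms because the classes $\Omega_{E/T}$ are defined over $\mathbb F_p$.

Apply Lemma 3.2 with the provisional value $\lg\kappa(\mathbf a)$ in place of $\nu(\mathbf a)$. It shows that (3.4) differs from $\lg\kappa(\mathbf a)$ by an even multiple of $m$. So (1) holds. Property (2) is trivial in these cases.

**Definition for other groups.** For a proper non-trivial normal subgroup $N$ put $\nu_N=\nu(\mathbf a_N)+\nu(\mathbf a/N)$. We claim that this is independent of $N$. For two such subgroups $M\le N$, Lemma 2.4 and induction give
$$\nu_N=\nu(\mathbf a_M)+\nu(\mathbf a_N/M)+\nu(\mathbf a/N)=\nu_M .$$
It therefore suffices to compare distinct minimal normal subgroups $N_1,N_2$, and we may assume $K=N_1\times N_2$. Then both factors are simple.

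If both are abelian, then $\nu_{N_1}=\lg\kappa(\mathbf a)=\nu_{N_2}$ by the multiplicativity of $\kappa$. Otherwise one factor is perfect, so the bimultiplicative commutator pairing $N_1\times N_2\to k^\times$ is trivial. Then $\mathbf a=\mathbf a_{N_1}\otimes\mathbf a_{N_2}$, and both numbers equal $\nu(\mathbf a_{N_1})+\nu(\mathbf a_{N_2})$.

We put $\nu(\mathbf a)=\nu_N$. Properties (1) and (2) follow.

**Verification of (3).** By Lemma 3.2 we may assume $|E|=p^2$, and (3) is then equivalent to $\Delta(\mathbf a)=m\,t(\mathbf a)$.

Suppose first that a subgroup $T_0$ of order $p$ acts trivially. Then $[\mathbf a]$ is inflated from $E/T_0$, so $t(\mathbf a)=0$. Also $\mathbf a(T_0)=\mathbf a$, and $\mathbf a(T)=\mathbf a(E)$ for the other $p$ subgroups $T$ of order $p$. Hence $\Delta(\mathbf a)=0$.

If $K$ has a proper non-trivial $E$-stable normal subgroup $N$, then Lemma 2.5 and (2) give $n_{\mathbf a}=n_{\mathbf a_N}+n_{\mathbf a/N}$. In this case (3) follows by induction.

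In the remaining case $E$ acts faithfully on $K$, and $K$ is characteristically simple. It is not abelian, since a non-cyclic abelian group has no faithful irreducible representation. So $K$ is a product of $r\in\{1,p,p^2\}$ non-abelian simple groups permuted transitively by $E$. For $r=1$ the assertion is (3.4).

Let $r>1$, and let $E_0<E$ be the common stabilizer of the factors. As above, $\mathbf a$ is a tensor product of $r$ isomorphic twisted blocks. The module $V$ is tensor induced from a capped endopermutation $kE_0$-module $V_1$. Since $2D(E_0)=0$, the module $V_1\otimes V_1$ is a permutation module, and so is $V\otimes V$. Thus $2[\mathbf a]=0$ and $t(\mathbf a)=0$.

To compute $\Delta(\mathbf a)$, suppose that a group $T$ of order $p$ freely permutes the factors of a twisted block $\mathbf b=\bigotimes_{u\in T}u(\mathbf b')$. Then
$$a\longmapsto\operatorname{Br}_T\Big(\prod_{u\in T}u(a)\Big)$$
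is a Frobenius-semilinear isomorphism $\mathbf b'\to\mathbf b(T)$. It is additive because the mixed terms are traces. So $\nu(\mathbf b(T))=\nu(\mathbf b)/p$ by (2). For $r=p^2$ this gives
$$\Delta(\mathbf a)=\nu(\mathbf a)\Big(1-\frac{p+1}{p}+\frac{p}{p^2}\Big)=0.$$
For $r=p$ it gives
$$\Delta(\mathbf a)=\nu(\mathbf a)-p\,\frac{\nu(\mathbf a)}p-\nu(\mathbf a(E_0))+p\,\frac{\nu(\mathbf a(E_0))}p=0 .$$
This completes the proof. ∎

**Corollary 3.5.** *Put $d(x)=\lfloor\nu(\mathbf a_x)/m\rfloor$ for $x\in X$. For every elementary interval $I=[x,z]$ we have $[\mathbf a_x]=\Psi(T_y\mapsto d(y))$ in $D(E_I)$.*

*Proof.* By Lemma 2.7 and (2), $\nu(\mathbf a_y)=\nu(\mathbf a_x(T_y))$ for $y\in I$. So $T_y\mapsto d(y)$ differs from $n_{\mathbf a_x}$ by a constant. ∎

## 4 Construction of the parallel transport

The prime $p$ is arbitrary again. By a *2-line* we mean a non-empty $k$-linear category whose morphism spaces are one-dimensional and whose non-zero morphisms are invertible. To $x\in X$ we assign the 2-line $\mathcal L_x$ of simple $S_x$-modules.

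### 4.1 Pure complexes

Let $E$ be elementary abelian. A *complex* will be a bounded chain complex of $\mathbb F_pE$-modules with a specified $E$-stable basis in each degree. We realize $C(T)$ on the $T$-fixed basis elements, so that $C(T)(T'/T)=C(T')$ holds strictly.

We call $C$ *pure* if each $C(T)$ has non-zero homology in exactly one degree $d_C(T)$. We write $hC=k\otimes_{\mathbb F_p}H_*(C)$. Up to shift, these are endosplit permutation resolutions in the sense of Rickard [Ric96], and $d_C$ is the h-mark function of Miller [Mil24]. The following lemma goes back to Bouc [Bou98].

**Lemma 4.1.** *Let $M$ be a complex such that every $M(T)$ has homology only in degree $0$. Then $M$ is the direct sum of a contractible complex and a permutation module in degree $0$.*

*Proof.* Suppose that the lowest non-zero term $M_j$ has $j<0$. Then $\partial:M_{j+1}\to M_j$ is surjective on all Brauer quotients. By induction on $|T|$, it is surjective on all $T$-fixed points. Since $M_j$ is a permutation module, $\partial$ splits, and we can remove a contractible summand. Positive degrees are treated by duality. ∎

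Applied to $\operatorname{Hom}(C,C)$, the lemma shows that $hC$ is a capped endopermutation module when $C$ is pure. Call two pure complexes *comparable* if $d_C=d_{C'}$ (for odd $p$), or if $[hC]=[hC']$ (for $p=2$).

**Lemma 4.2.** *Comparability is preserved by restriction and by $C\mapsto C(T)$. For comparable $C,C'$ there are canonical linear maps*
$$\beta_T:\operatorname{Hom}_{kT}(hC,hC')\longrightarrow\operatorname{Hom}_k\big(h(C(T)),h(C'(T))\big),$$
*defined over $\mathbb F_p$, which identify the target with $\operatorname{Hom}_k(hC,hC')(T)$. They respect identities, composition, the action of $E$ and restriction to subgroups containing $T$. For $T\le T'$ we have $\beta_{T'/T}\beta_T=\beta_{T'}$ on $T'$-linear maps.*

*Proof.* We work over $\mathbb F_p$ and extend scalars afterwards.

Assume first $d_C=d_{C'}$. Then Lemma 4.1 applies to $M=\operatorname{Hom}(C,C')$, because $M(T)=\operatorname{Hom}(C(T),C'(T))$. It shows that $H_0(M^T)\to H_0(M)^T$ is bijective and that $H_0(M^T)\to H_0(M(T))$ induces an isomorphism $H_0(M)(T)\cong H_0(M(T))$. In other words, a $T$-linear map on homology lifts to a $T$-linear chain map, uniquely up to $T$-linear homotopy. We define $\beta_T$ by taking the Brauer quotient of this chain map. All assertions follow from the corresponding facts for chain maps. This settles the case of odd $p$.

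Let $p=2$. The case $C=C'$ shows that $h(C(T))\cong(hC)[T]$, so comparability is preserved. Let $C_1,\dots,C_r$ be comparable, and put $S=\operatorname{End}_{\mathbb F_2}(\bigoplus_iH_*(C_i))$. By the Noether–Deuring theorem, $S$ is a permutation module. Taking Brauer quotients in $S\otimes S^{\rm op}\cong\operatorname{End}(S)$ shows that $S(T)$ is central simple. By Wedderburn's theorem, $S(T)=\operatorname{End}(W)$ for an $\mathbb F_2$-space $W$.

The projections onto the summands give $W=\bigoplus_iW_i$, and the first case gives isomorphisms $\operatorname{End}(W_i)\cong\operatorname{End}(H_*(C_i(T)))$. Since $\mathbb F_2^\times=1$, each is induced by a unique linear isomorphism. So they extend uniquely to an algebra isomorphism
$$S(T)\cong\operatorname{End}\Big(\bigoplus_iH_*(C_i(T))\Big).$$
Its components define $\beta_T$. By uniqueness, they do not depend on the family $(C_i)$ and satisfy all the stated compatibilities. ∎

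### 4.2 Fundamental complexes

**Definition 4.3.** A *fundamental complex* of an elementary interval $I=[x,z]$ is a pair $\gamma=(C,\rho)$ consisting of

- a pure complex $C$ over $E_I$, with $d_C(T_y)=d(y)$ for all $y\in I$ if $p$ is odd;
- an $E_I$-equivariant algebra isomorphism $\rho$ from $S_x$ onto a corner $i\operatorname{End}_k(hC)\,i$, where $i$ is an $E_I$-fixed idempotent.

We write $V_x(\gamma)=\rho(1)hC\in\mathcal L_x$.

**Lemma 4.4.** *Every elementary interval has a fundamental complex.*

*Proof.* Put $E=E_I$. Choose $n=\sum a_T\omega_T$ with $\Psi(n)=[\mathbf a_x]$. For odd $p$ we take $n(T_y)=d(y)$, as Corollary 3.5 allows.

For $T<E$ let $C_T$ be the augmentation $\mathbb F_p[E/T]\to\mathbb F_p$ in degrees $1$ and $0$. Let $C_E$ be $\mathbb F_p$ in degree $1$. These complexes are pure with $d_{C_T}=\omega_T$. Hence $C=\bigotimes_TC_T^{\otimes a_T}$, with duals for negative exponents, is pure with $d_C=n$. The module $U=hC$ has class $[\mathbf a_x]$.

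Let $V\in\mathcal L_x$. Then $U^*\otimes V\cong kY$ for an $E$-set $Y$ with a fixed point. Since $k$ is a summand of $U\otimes U^*$, the module $V$ is a summand of $U\otimes kY=h(C\otimes\mathbb F_pY)$. This gives a fundamental complex with underlying complex $C\otimes\mathbb F_pY$. ∎

The fundamental complexes of $I$ form a 2-line $\operatorname{Fund}(I)$ with
$$\operatorname{Hom}(\gamma,\gamma')=\operatorname{Hom}_{S_x}(V_x(\gamma),V_x(\gamma')).$$
Their underlying complexes are comparable. For $p=2$ this holds because $V_x(\gamma)$ is a capped summand of $hC$.

We now define restriction to a subinterval $J=[y,y']$. By Lemmas 2.7 and 4.2, the composite
$$\rho_y:\ S_y\subset S_x(T_y)\xrightarrow{\ \rho(T_y)\ }\operatorname{End}_k(hC)(T_y)\xrightarrow{\ \beta_{T_y}\ }\operatorname{End}_k\big(h(C(T_y))\big)$$
is an equivariant isomorphism onto a corner. So $\gamma|_J=(\operatorname{Res}_{E_J}C(T_y),\rho_y)$ is a fundamental complex of $J$. We write $V_y(\gamma)\in\mathcal L_y$ for the image of $\rho_y(1)$.

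A morphism $u:\gamma\to\gamma'$ is $E_I$-linear, since $E_I$ acts trivially on the line $\operatorname{Hom}(\gamma,\gamma')$. Put $\tilde u=u\rho(1):hC\to hC'$. Applying $\beta_{T_y}$ to the equations $\tilde u\rho(s)=\rho'(s)\tilde u$ for $s\in S_x^{T_y}$ shows that $\beta_{T_y}(\tilde u)$ restricts to an $S_y$-linear map
$$u_y:V_y(\gamma)\to V_y(\gamma').$$

**Lemma 4.5.** *These assignments are linear functors $\operatorname{Fund}(I)\to\operatorname{Fund}(J)$, and they are strictly transitive in $J$.*

*Proof.* Functoriality follows from the multiplicativity of $\beta$. Let $y\le w$ in $I$. The inclusion $S_w\subset S_x(T_w)$ is the composite
$$S_w\subset S_y(T_w/T_y)\subset S_x(T_y)(T_w/T_y),$$
because all these maps come from $K_w\le K_y\le K_x$. The transitivity of $\beta$ now gives $(\rho_y)_w=\rho_w$. It also gives $(u_y)_w=u_w$, since $\beta_{T_w/T_y}(\rho_y(1))$ is the identity on $V_w(\gamma)$. ∎

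### 4.3 Definition on elementary intervals

Consider objects $\xi=(x,V)$ and $\eta=(y,W)$ with $V\in\mathcal L_x$ and $W\in\mathcal L_y$. If $[x,y]$ is elementary, we define the *transport line* by the coend
$$L(\eta,\xi)=\int^{\gamma\in\operatorname{Fund}([x,y])}\operatorname{Hom}_{S_y}(V_y(\gamma),W)\otimes\operatorname{Hom}_{S_x}(V,V_x(\gamma)).$$
It is spanned by bilinear symbols $[\psi,\gamma,\varphi]$, subject to
$$[\psi u_y,\gamma,\varphi]=[\psi,\gamma',u_x\varphi]\qquad(u:\gamma\to\gamma').\tag{4.6}$$
Since $\operatorname{Fund}([x,y])$ is a 2-line, the term of any one $\gamma$ maps isomorphically onto the coend. For $x=y$, composition identifies $L(\eta,\xi)$ with $\operatorname{Hom}_{S_x}(V,W)$.

Let $x\le y\le z$ with $[x,z]$ elementary. Choose $\gamma\in\operatorname{Fund}([x,z])$ and put
$$[\psi',\gamma|_{[y,z]},\varphi']\circ[\psi,\gamma|_{[x,y]},\varphi]=(\varphi'\psi)\,[\psi',\gamma,\varphi],$$
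where $\varphi'\psi\in\operatorname{End}_{S_y}(V_y(\gamma))=k$. By (4.6) and Lemma 4.5, this composition does not depend on $\gamma$. It is an isomorphism of lines. It is associative within any elementary interval, as one sees by using a single fundamental complex of that interval.

### 4.4 Definition on arbitrary intervals

**Lemma 4.7** (Gluing Lemma). *The transport lines extend canonically to all $x\le y$ in $X$, with associative composition isomorphisms $L(\eta,\theta)\otimes L(\theta,\xi)\to L(\eta,\xi)$.*

*Proof.* We use induction on $|Q_y:Q_x|$. Suppose that $[x,y]$ is not elementary. Then $Q_x$ does not contain the Frattini subgroup $\Phi$ of $Q_y$. The open interval $(x,y)$ is the poset of subgroups $Q_x<R<Q_y$. It is non-empty and contractible by the conical contraction
$$R\le R\Phi\ge Q_x\Phi .$$

For $\theta=(w,U)$ with $x<w<y$, consider the line $M(\theta)=L(\eta,\theta)\otimes L(\theta,\xi)$. If $\theta'=(w',U')$ with $w\le w'<y$, choose $0\ne\lambda\in L(\theta',\theta)$ and define
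$$M(\theta)\to M(\theta'),\qquad(\mu\circ\lambda)\otimes\mu'\mapsto\mu\otimes(\lambda\circ\mu').$$
This isomorphism does not depend on $\lambda$. These maps are transitive by associativity on shorter intervals. So $M$ is a local system of lines on a category equivalent to the contractible poset $(x,y)$. Its colimit
$$L(\eta,\xi)=\int^{\theta}L(\eta,\theta)\otimes L(\theta,\xi)$$
is therefore a line, and each $M(\theta)$ maps isomorphically onto it.

These isomorphisms define composition through an interior point. Composition with morphisms of $\mathcal L_x$ and $\mathcal L_y$ is induced by their actions on the two tensor factors. Associativity for $x\le w\le w'\le y$ is the defining relation of the coend if $w$ and $w'$ are both interior. Otherwise it follows from the definition of these actions. ∎

Let $G\trianglelefteq\Gamma$. An element $g\in\Gamma$ sends $(x,V)$ to $(gx,{}^gV)$, where ${}^gV$ is the space $V$ with $h$ acting as $g^{-1}hg$. We have $d(gx)=d(x)$, and no choices were made in the definition of $L$. So transport of structure gives a strict action $\lambda\mapsto g\lambda$ on the transport lines, compatible with composition.

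For $c\in C_G(Q_x)$ let $j_c\in L(\xi,c\xi)$ be the isomorphism ${}^cV\to V$, $v\mapsto cv$.

**Lemma 4.8.** *For $x\le y$, $\lambda\in L(\eta,\xi)$ and $c\in C_G(Q_y)$ we have $j_c\circ c\lambda=\lambda\circ j_c$.*

*Proof.* We can factor $\lambda$ along a chain of elementary intervals, and $c$ centralizes every subgroup in the chain. So assume that $[x,y]$ is elementary and $\lambda=[\psi,\gamma,\varphi]$ with $\gamma=(C,\rho)$.

The fundamental complex $c\gamma$ has the same underlying complex $C$, and $V_w(c\gamma)={}^cV_w(\gamma)$ for all $w$. The morphism $u=j_c:c\gamma\to\gamma$ has $\tilde u=\rho(c\bar e_x)$. Since $\operatorname{Br}_{T_y}(c\bar e_x)\bar e_y=c\bar e_y$, we obtain $u_y=j_c$. Now (4.6) gives
$$j_c\circ c\lambda=[\psi u_y,c\gamma,\varphi]=[\psi,\gamma,u_x\varphi]=\lambda\circ j_c.\qquad∎$$

### 4.5 The Main Theorem

A *central extension* of a category $\mathcal D$ by $k^\times$ is a category with the same objects and free $k^\times$-actions on its morphism sets, such that composition is equivariant in each variable and the quotient is $\mathcal D$. Such extensions are classified by $H^2(\mathcal D;k^\times)$.

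**Theorem 4.9.** *Let $G$ be a normal subgroup of a finite group $\Gamma$.*

1. *The category $\mathcal D_\Gamma$ has a central extension $\widehat{\mathcal D}_\Gamma$ by $k^\times$ whose automorphism groups are the Clifford extensions (1.1).*
2. *An isomorphism $(\Gamma,G)\to(\Gamma',G')$ together with an automorphism $\sigma$ of $k$ induces an isomorphism $\mathcal D_\Gamma\to\mathcal D_{\Gamma'}$. It lifts to a $\sigma$-semilinear isomorphism of the extensions.*
3. *For every block of $kG$ with fusion system $\mathcal F$ there is a class $\alpha\in H^2(\mathcal F^c;k^\times)$ which restricts to $\alpha_Q$ for all centric $Q$. It is inflated from the centric orbit category.*

*Proof.* (1) Choose one object $\xi=(x,V)$ over each $x\in X$. Define a category whose morphisms $x\to y$ are the pairs $(g,\lambda)$ with $g\in\Gamma$, $gx\le y$ and $0\ne\lambda\in L(\eta,g\xi)$. Composition is
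$$(h,\mu)(g,\lambda)=(hg,\ \mu\circ h\lambda).$$
The map $s_x(c)=(c,j_c)$ is a homomorphism from $C_G(Q_x)$ to the automorphism group of $x$. For $c\in C_G(Q_y)$, Lemma 4.8 gives
$$s_y(c)\,(g,\lambda)=(g,\lambda)\,s_x(g^{-1}cg).$$
So composition descends to the orbits $(g,\lambda)\,s_x(C_G(Q_x))$. These are the morphisms of $\widehat{\mathcal D}_\Gamma$.

Since $C_G(Q_x)$ acts freely on the first coordinate, $k^\times$ acts simply transitively on the fibres of $\widehat{\mathcal D}_\Gamma\to\mathcal D_\Gamma$. For $g\in\Gamma_x$ we have $L(\xi,g\xi)=\operatorname{Hom}_{S_x}({}^gV,V)$. Hence the automorphism group of $x$ is exactly (1.1).

(2) Different choices of the objects $\xi$ give isomorphic extensions. The invariant $\nu$ is preserved by semilinear isomorphisms, and the pure complexes and the maps $\beta_T$ are defined over $\mathbb F_p$. So the given isomorphism transports fundamental complexes and transport lines, semilinearly and compatibly with all operations above.

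(3) Take $\Gamma=G$ and a maximal Brauer pair $(P,e)$ of the block. The full subcategory of $\mathcal D_G$ on the centric pairs below $(P,e)$ is $\mathcal F^c$. Let $\alpha$ be the inverse of the class of the restricted extension. It restricts to $\alpha_Q$ by (1).

Each $p$-group $\operatorname{Inn}(Q)$ lifts uniquely to the extension. Write $\hat u$ for the lift of conjugation by $u\in Q$. If $\hat f$ lifts $f:Q\to R$, then
$$\hat f\,\hat u=\chi(u)\,\widehat{f(u)}\,\hat f$$
for a homomorphism $\chi:Q\to k^\times$, which must be trivial. We can therefore divide the morphism sets on the left by the lifted inner automorphisms. The result is an extension of the orbit category whose pullback is the given extension. ∎

**Corollary 4.10.** *If the idempotent $e$ of the maximal Brauer pair $(P,e)$ has coefficients in $\mathbb F_q$, then $\alpha^{q-1}=1$.*

*Proof.* The automorphism $t\mapsto t^q$ of $k$ fixes $(P,e)$, hence all pairs below it. It induces the identity on $\mathcal F^c$. So $\alpha^q=\alpha$ by Theorem 4.9 (2). ∎

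**Remark 4.11.** Solutions of the gluing problem need not be unique [Par10]. Our construction singles out one solution for every block. For $p=2$ it involves no choices and does not use the classification of finite simple groups. For odd $p$ it depends only on the function $\lg$, which is chosen once for all groups.

## 5 Splitting rules for Dade algebras

Dade's splitting theorem [Pui86] compares the Clifford extensions at the two ends of a normal inclusion, using only the endopermutation module involved. It is tempting to solve the gluing problem by making these comparisons transitive. We show that this is impossible for odd $p$.

For a capped endopermutation $kP$-module $V$, let $N(V)$ be the group of pairs $(s,f)\in\mathrm{GL}(V)\times\operatorname{Aut}(P)$ such that $sus^{-1}=f(u)$ on $V$ for all $u\in P$.

**Definition 5.1.** A *splitting rule* assigns to every $(P,V)$ a homomorphism
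$$\pi_V:N(V)\to\big(\operatorname{End}_k(V)(P)\big)^\times=\mathrm{GL}(V[P])$$
with the following properties.

- Conjugation by $\pi_V(s,f)$ is the automorphism induced by $s$, and $\pi_V(s,\mathrm{id})=\operatorname{Br}_P(s)$.
- The rule is natural for isomorphisms of $(P,V)$.
- If $i\in\operatorname{End}_{kP}(V)$ is an idempotent commuting with $s$ and $iV$ is capped, then $\pi_{iV}(s|_{iV},f)=\operatorname{Br}_P(i)\,\pi_V(s,f)$.

The rule is *transitive* if, for every $f$-stable normal subgroup $T$ of $P$,
$$\pi_V(s,f)=\pi_{V[T]}\big(\pi_{\operatorname{Res}_TV}(s,f|_T),\ \bar f\,\big),$$
where $\bar f$ is the induced automorphism of $P/T$.

**Proposition 5.2.** *For odd $p$ there is no transitive splitting rule, even for groups of order at most $p^2$.*

*Proof.* Let $U$ be the augmentation ideal of $k[\mathbb Z/p]$. Denote inversion on an abelian group by $\iota$, and let $s_0$ be the involution that it induces on $U$. The Brauer quotients of $\operatorname{End}_k(k)$ and $\operatorname{End}_k(U)$ at $\mathbb Z/p$ are both $k$. Hence
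$$\varepsilon_0=\pi_k(1,\iota),\qquad\varepsilon_1=\pi_U(s_0,\iota)$$
are signs. Let $P=(\mathbb Z/p)^2$ act factorwise on $V=U\otimes U$, and put $s=s_0\otimes s_0$. We compute $\pi_V(s,\iota)$ in two ways.

First let $T$ be the first factor, so that $V[T]=U$. Decomposing the second tensor factor into lines shows that $\pi_{\operatorname{Res}_TV}(s_0\otimes1,\iota)=\varepsilon_1$. Since $1\otimes s_0$ is $T$-linear, we obtain $\pi_{\operatorname{Res}_TV}(s,\iota)=\varepsilon_1s_0$. Transitivity gives
$$\pi_V(s,\iota)=\pi_U(\varepsilon_1s_0,\iota)=\varepsilon_1^2=1 .$$

Now let $T$ be the diagonal. For the dihedral group of order $2p$, the module $U$ is the Heller translate of $k$. Its top is the sign representation, because $u^{-1}-1\equiv-(u-1)$ modulo $U^2$. The projective cover of $U$ has dimension $p$, so the second Heller translate of $k$ is its socle, which is again the sign representation. Thus, as a module for $T\rtimes\langle s\rangle$, the module $V$ is the sum of the sign representation and a projective module. It follows that $V[T]=k$ and $\pi_{\operatorname{Res}_TV}(s,\iota)=-\varepsilon_0$. Transitivity gives
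$$\pi_V(s,\iota)=\pi_k(-\varepsilon_0,\iota)=-\varepsilon_0^2=-1,$$
a contradiction. ∎

**Remark 5.3.** The Dade class in this proof already occurs for solvable groups. Let $\ell\equiv-1\pmod p$ be an odd prime. A subgroup of order $p$ of $\mathrm{SL}_2(\ell)$ acts on the extraspecial group of order $\ell^3$ and exponent $\ell$, fixing exactly the centre. For the block $\mathbf a$ of a faithful simple module, passing to fixed points changes $\kappa$ from $\ell^2$ to $\ell$. So $[\mathbf a]=[U]$ by Lemma 2.6, and $\mathbf a\otimes\mathbf a$ has the class of $V$.

Along the diagonal subgroup, the Dade class of $\mathbf a\otimes\mathbf a$ is zero, while the function $n_{\mathbf a\otimes\mathbf a}$ changes by twice an odd integer. This is the information that the dimension function retains and a splitting rule loses.
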